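\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbf{R}}
\newcommand{\p}{\partial}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\WF}{\mathrm{WF}_A}

\title[Areas of extremal surfaces]{Generic uniqueness and stability for the recovery of a spacetime from areas of extremal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the recovery of a time-dependent Lorentzian metric in dimension $n\geq4$ from the areas of spacelike extremal submanifolds of codimension two anchored at the boundary. The metric is unknown in a compact region, where every covector is assumed to be conormal to such a submanifold. We prove that a generic smooth metric is determined up to isometry, with no closeness assumption on the competing metric. Near an open dense set of metrics, which includes the analytic ones, a finite-dimensional family of areas gives Lipschitz stability.

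The stability theorem also holds for the full Riemannian metric and minimal hypersurfaces in dimension $n\geq3$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the recovery of a Lorentzian metric from the areas of its spacelike extremal submanifolds of codimension two. According to Hubeny, Rangamani and Takayanagi \cite{HRT}, these areas are the entanglement entropies of a field theory on the boundary, and the question is the covariant form of the \emph{bulk reconstruction problem}. Its static form \cite{RT} asks for a Riemannian metric, given the areas of minimal hypersurfaces.

Let us first look at the linearization in Minkowski space. Take a compactly supported symmetric $2$-tensor field $f$ and a spacelike plane $P$ of codimension two. When $f$ is added to the metric, the area of $x+P$ changes to first order by one half of $\int_{x+P}\tr_Pf\,dA$. These integrals determine $\tr_P\hat f(\xi)$ for all $\xi$ conormal to $P$, and they vanish if $f$ is a Lie derivative of the metric. There is a second degeneracy. If $\xi$ is null, $h(\xi^\sharp,\cdot)=0$ and $\tr h=0$, then $\tr_Ph=0$ for every such $P\subset\ker\xi$. Thus planes miss the polarizations of gravitational waves. We will see that the shear of curved extremal surfaces detects them, one order lower.

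Let $N\subset\R^n$, $n\geq4$, be a compact connected domain with real analytic boundary. The unknown region is a smoothly embedded closed ball $M\subset N^{int}$. Let $g$ be a smooth Lorentzian metric on $N$. We impose no field equation, symmetry or causality condition. We call $g$ analytic if it extends analytically to a neighborhood of $N$.

\begin{definition}
A \emph{probe} is a compact connected embedded spacelike submanifold $\Sigma\subset N$ of codimension two with zero mean curvature, transversal to $\p N$, such that $\p\Sigma=\Sigma\cap\p N\neq\emptyset$ and no nonzero Jacobi field vanishes on $\p\Sigma$. A collection of probes is \emph{ample} if every nonzero covector over $M$ is conormal to one of them. A metric is ample if it has an ample collection.
\end{definition}

Ampleness is borrowed from \cite{BLST}, and it is an open condition on $g$. If $N$ is convex, it holds for the Minkowski metric, and for the anti-de Sitter metric written on the product of the time axis with the Klein ball. In both cases the planes $\{t=\mathrm{const},\ x\cdot\theta=\mathrm{const}\}$ form an ample collection.

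Every $\Gamma\subset\p N$ close to the boundary of a probe $\Sigma$ bounds a unique probe close to $\Sigma$. Its area, as a function of $\Gamma$, defines the \emph{area germ} of $\Sigma$. A \emph{finite-dimensional family} $\cP$ is a finite disjoint union of closed balls smoothly parametrizing probes. If we keep their boundaries and perturb the metric, we obtain an area function $A_g\in C^\infty(\cP)$. Its linearization in $g$ is $\frac12T_g$, where
\[
T_gf(\Sigma)=\int_\Sigma\tr_\Sigma f\,dA
\]
is the \emph{extremal surface transform}. We write $d_gV=\mathcal L_Vg$. Since probes are extremal,
\begin{equation}\label{kernel}
T_gd_gV=0\qquad\text{if }V|_{\p N}=0.
\end{equation}
We call $T_g$ \emph{s-injective} if every smooth field that is supported in $M$ and lies in the kernel has this form.

The following cases of the area problem have been treated before.
\begin{itemize}
\item Riemannian metrics: uniqueness for $n=3$ under geometric hypotheses \cite{ABN}, and further recovery results for the full metric in \cite{CLLT}. See also \cite{GSUZ} on the linearized problem and \cite{Ch} on higher codimension.
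\item Riemannian metrics, $n\geq3$: local uniqueness and H\"older stability for a conformal factor, near an ample analytic metric \cite{BLST}.
\item Riemannian metrics, $n=3$: local uniqueness and stability for a conformal factor, near a generic area simple metric, from a three-dimensional family \cite{ALLS}.
\item Any signature: a uniqueness argument for two-dimensional extremal discs, with no genericity assumption \cite{BCFK}. In codimension two this requires $n=4$.
\end{itemize}

\subsection*{Main results}

\begin{theorem}\label{stab}
There are an integer $m=m(n)$ and a set $\mathcal G$ of ample Lorentzian metrics that contains all ample analytic metrics, is $C^m$-open, and is $C^\infty$-dense among ample metrics, with the following property. For each metric in $\mathcal G$ there are a $C^m$-neighborhood $\mathcal U$, a finite-dimensional family $\cP$ and $C>0$ such that:
\begin{enumerate}
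\item[(a)] If $g\in\mathcal U$ and $f$ is smooth and supported in $M$, then for some $V$ vanishing on $\p N$
\[
\|f-d_gV\|_{H^1(N)}\leq C\|T_gf\|_{C^{n+3}(\cP)}.
\]
In particular $T_g$ is s-injective.
\item[(b)] If $g_1,g_2\in\mathcal U$ agree outside $M$, then for some diffeomorphism $\psi$ of $N$ fixing $\p N$ pointwise
\[
\|\psi^*g_2-g_1\|_{H^1(N)}\leq C\|A_{g_2}-A_{g_1}\|_{C^{n+3}(\cP)}.
\]
\end{enumerate}
\end{theorem}

By interpolation, (b) gives $\|\psi^*g_2-g_1\|_{C^2}\leq C\|A_{g_2}-A_{g_1}\|_{L^\infty}^\mu$ for every $\mu<1$, under an a priori bound on sufficiently many derivatives of $g_1$ and $g_2$.

In the next theorem the two metrics need not be close.

\begin{theorem}\label{global}
There is a residual set $\mathcal R$ of smooth Lorentzian metrics on $N$ with the following property. Let $g\in\mathcal R$, and let $g'$ be any smooth Lorentzian metric equal to $g$ outside $M$. Suppose that $g'$ has an ample collection of probes, each having the same boundary and the same area germ as some probe of $g$. Then $g'=\psi^*g$ for a diffeomorphism $\psi$ of $N$ that is the identity outside $M$.
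\end{theorem}

\begin{theorem}\label{riem}
Theorem \ref{stab} holds for Riemannian metrics in dimension $n\geq3$, with probes of codimension one.
\end{theorem}

To our knowledge, uniqueness for spacetimes without symmetry was open for $n\geq5$, and H\"older stability for the full metric was open in every dimension and in both signatures. Two restrictions remain. We do not prove uniqueness for every smooth metric, and we do not treat metrics that differ outside a compact region.

The arguments of \cite{ABN,BCFK} pass through the Calder\'on problem for the Jacobi operator. Uniqueness in the smooth anisotropic Calder\'on problem has recently been announced for the scalar Laplacian \cite{OAI}. Here the Jacobi operator is a system with an indefinite fiber metric, and Calder\'on problems are exponentially unstable \cite{Ma}, so we take a different route. For comparison with the light ray transform, see \cite{BMO}.

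\subsection*{Outline of the proof}
We adapt the scheme that de Hoop, Saksala, Uhlmann and Zhai \cite{dHSUZ} used for the mixed ray transform, which goes back to Stefanov and Uhlmann \cite{SU}. One removes the natural kernel by an elliptic boundary value problem, proves that the normal operator is elliptic on what remains, treats analytic metrics, and perturbs. In \cite{dHSUZ} ellipticity appears once the trace part of the tensor, which is invisible, has been split off. Here both the trace along the surface and the trace-free part are visible, but at different orders.

Section \ref{s:dec} fixes the gauge. Section \ref{s:fam} builds families of probes by Runge approximation, an idea used in \cite{BLST} to verify the Bolker condition of \cite{Gu}. The main new step is in Section \ref{s:ell}, where we obtain an elliptic system by adding the linearized Ricci tensor to the unknowns. The identity behind this is a linearized Raychaudhuri equation. A link between area variations and the linearized Einstein equations is familiar from \cite{FGHMV}. Sections \ref{s:stab} and \ref{s:an} prove Theorem \ref{stab}. In Section \ref{s:gen} we derive Theorem \ref{global} from the Fredholm estimate and a counting argument. Section \ref{s:riem} gives the changes needed for Theorem \ref{riem}.

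\section{Decomposition of tensor fields}\label{s:dec}

Fix a smooth reference metric $g_0$. We say that a smooth metric $g$ is \emph{near} $g_0$ if $\|g-g_0\|_{C^m}$ is small. The integer $m$ will be increased finitely many times, by amounts depending only on $n$. All constants are uniform for $g$ near $g_0$.

Let $\delta$ be the formal adjoint of $d_{g_0}$ for the \emph{Euclidean} $L^2$ products. We keep $\delta$ fixed when $g$ varies. For every $g$, the range of the symbol of $d_g$ consists of the tensors $\xi\otimes v+v\otimes\xi$, which we call \emph{potential}. The symbol $\sigma(\delta)$ is injective on them.

\begin{lemma}\label{korn}
Let $\Omega$ be $N$, or $N$ minus the interior of a smooth closed ball in $N^{int}$. For a fixed integer $s\geq0$ and $g$ near $g_0$,
\[
\|V\|_{H^{s+1}(\Omega)}\leq C\|d_gV\|_{H^s(\Omega)}\qquad\text{if }V|_{\p N}=0.
\]
Moreover $\delta d_g\colon H^{s+1}\cap H^1_0(N)\to H^{s-1}(N)$ is invertible.
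\end{lemma}

\begin{proof}
Both claims survive perturbation, so let $g=g_0$. For $v=V^\flat$ we have $(d_gV)_{ab}=\p_av_b+\p_bv_a-2\Gamma^c_{ab}v_c$. Korn's inequality for $v$ and its derivatives gives the estimate with an extra term $\|V\|_{L^2}$. By compactness this term can be dropped if the kernel is trivial.

Let $V$ be a Killing field vanishing on $\p N$, and let $r$ be a defining function of $\p N$. On $\p N$ the tensor $\nabla v$ is antisymmetric and of the form $dr\otimes w$, hence zero. A Killing field is determined by its $1$-jet at a point, so $V=0$.

The case $\Omega=N$, $s=0$ says that $\delta d_{g_0}$ is coercive on $H_0^1$. The Lax--Milgram lemma and elliptic regularity give the last claim.
\end{proof}

Consequently every $f$ has a unique decomposition
\begin{equation}\label{dec}
f=f^s+d_gV,\qquad \delta f^s=0,\quad V|_{\p N}=0,
\end{equation}
and $f\mapsto f^s$ is bounded on $H^1$. The nonlinear counterpart is obtained as in \cite{CDS}.

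\begin{lemma}\label{gauge}
Fix an integer $s>n/2+2$. For $g$ near $g_0$ there is a diffeomorphism $\psi_g$ of $N$, fixing $\p N$ pointwise, such that $\hat g:=\psi_g^*g$ satisfies $\delta(\hat g-g_0)=0$. We have $\psi_{g_0}=\mathrm{id}$, and $g\mapsto(\psi_g,\hat g)$ is Lipschitz from $C^m$ to $H^{s+1}\times H^s$.
\end{lemma}

\begin{proof}
Extend the metrics beyond $N$ by a fixed linear extension operator. The map $(W,g)\mapsto\delta((\mathrm{id}+W)^*g-g_0)$ is $C^1$ from a neighborhood of $(0,g_0)$ in $(H^{s+1}\cap H^1_0)\times C^m$ to $H^{s-1}$. Its $W$-derivative at $(0,g_0)$ is $\delta d_{g_0}$, so the implicit function theorem applies. The equation for $W$ is a quasilinear strongly elliptic system. Hence $W$ is smooth, and its derivatives are bounded in terms of those of $g$.
\end{proof}

\section{Families of extremal surfaces}\label{s:fam}

Fix a compact set $K\subset N^{int}$ with $M\subset K^{int}$.

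\subsection{Perturbation of a probe}
Let $\Sigma$ be a probe of $g_0$, and let $\nu\subset\Sigma\times\R^n$ be a bundle complementary to $T\Sigma$. Take the defining function $r$ analytic, and a vector field $Y$ tangent to $\Sigma$ and transversal to $\p N$. For $x$ near $\p\Sigma$ and small $w\in\nu_x$, define $t(x,w)$ by $r(x+w+tY(x))=r(x)$. Let $\chi$ be a cut-off, equal to $1$ near $\p\Sigma$ and supported in a thin collar away from $K$. The submanifolds close to $\Sigma$ with boundary on $\p N$ are the images of
\[
x\mapsto x+w(x)+\chi(x)\,t(x,w(x))\,Y(x)
\]
for small sections $w$ of $\nu$. The boundary is determined by $w|_{\p\Sigma}$. In all our families, $w|_{\p\Sigma}$ depends linearly on a parameter $\sigma$ in a small closed ball.

\begin{lemma}\label{ift}
For $g$ near $g_0$ and $\Gamma$ near $\p\Sigma$, there is a unique probe of $g$ near $\Sigma$ with boundary $\Gamma$. It depends continuously on $(g,\Gamma)$ in the $C^\infty$ topologies. For a finite-dimensional family $\cP$, the map $g\mapsto A_g$ is $C^2$ from $C^m$ to $C^{n+3}(\cP)$. For a sufficiently large $s=s(n)$, and $g$, $g+f$ near $g_0$,
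\begin{equation}\label{taylor}
\|A_{g+f}-A_g-\tfrac12T_gf\|_{C^{n+3}(\cP)}\leq C\|f\|^2_{H^s}\leq C\|f\|_{L^2}\|f\|_{H^{2s}}.
\end{equation}
If $g_0$ is analytic, we can choose $\nu$ so that, for $g=g_0$, the incidence set $\{(x,\sigma):x\in\Sigma_\sigma\}$ is an analytic manifold over a neighborhood of $K$.
\end{lemma}

\begin{proof}
The mean curvature, projected to $\nu$, is a $C^l$ function of $(g,w)\in C^{l+3}\times C^{2,\alpha}$ with values in $C^\alpha$. Its $w$-derivative at $(g_0,0)$ is the Jacobi operator $L$, whose principal part is the scalar Laplacian. The Dirichlet problem for $L$ has index zero, so it is invertible. The implicit function theorem and Schauder estimates give the first claims. They also show that any fixed number of derivatives of $w(x,\sigma)$ depends continuously on a fixed number of derivatives of $g$. Since the surfaces are critical, $A_g$ has derivative $\frac12T_g$. Taylor's formula and interpolation give \eqref{taylor}.

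Let $g_0$ be analytic. By Morrey's theorem \cite{Mo}, $C^{2,\alpha}$ solutions of analytic nonlinear elliptic systems of second order are analytic. So $\Sigma^{int}$ is analytic, and by approximation we can take $\nu$ analytic over it. The mean curvature is now an analytic map of Banach spaces, and $w$ extends holomorphically to small complex $\sigma$. Adding $\Delta_\sigma w=0$ to the equation produces a strongly elliptic system in $(x,\operatorname{Re}\sigma,\operatorname{Im}\sigma)$, which is analytic off $\supp\chi$. Morrey's theorem shows that $w$ is jointly analytic there.
\end{proof}

\subsection{Rich families}
An infinitesimal variation of $\p\Sigma$ in $\p N$ determines a Jacobi field $u$. We denote by $\Phi_x$ the linear map that sends the variation to $u(x)\in T_xN/T_x\Sigma$.

\begin{lemma}\label{runge}
At distinct interior points $x_1,\dots,x_p$ of a probe, the $2$-jets of a Jacobi field can be prescribed freely, subject only to $Lu(x_i)=0$. For interior $x$, the map $\Phi_x$ is given by a smooth density on $\p\Sigma$.
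\end{lemma}

\begin{proof}
A functional $\mu$ on these jets is a distribution of order at most two supported at the $x_i$. Solve $L^tv=\mu$ with $v|_{\p\Sigma}=0$. By Green's formula, for a Jacobi field $u$ the number $\mu(u)$ is the pairing of $u|_{\p\Sigma}$ with the normal derivative of $v$. This proves the last claim.

If $\mu$ annihilates all Jacobi fields, then $v$ has zero Cauchy data. The complement of the $x_i$ is connected because $\dim\Sigma\geq2$. Unique continuation for systems with scalar elliptic principal part \cite{Ar} shows that $v$ is supported at the $x_i$. As $L^t$ raises the order of such a distribution by exactly two, $v$ is a sum of point masses. Thus $\mu(u)=\sum_i\langle v_i,Lu(x_i)\rangle$.
\end{proof}

Within a family $\Sigma_\sigma$ we use only the variations coming from $\sigma$. We call the family \emph{rich} if for every $\sigma$:
\begin{enumerate}
\item[(R1)] at each $x\in\Sigma_\sigma\cap K$, its Jacobi fields realize all $2$-jets with $Lu(x)=0$;
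\item[(R2)] for distinct $x,y\in\Sigma_\sigma\cap K$, the map $(\Phi_x,\Phi_y)$ is onto.
\end{enumerate}
Near the diagonal, (R2) follows from (R1) by taking difference quotients. Hence, by Lemma \ref{runge} and compactness, finitely many variations achieve both conditions at $\sigma=0$, and the conditions persist for small $\sigma$ and $g$ near $g_0$. So every probe is the center of a rich family.

Condition (R1) says that the map from $(x,\sigma)$ to the $2$-jet of $\Sigma_\sigma$ at $x$ is a submersion into the manifold of $2$-jets with zero mean curvature. In particular the conormals of the interior members fill an open set over $K^{int}$, and any compact part of this set remains covered when $g$ is perturbed. Therefore ampleness is open.

From now on $g_0$ is ample. By compactness we fix slightly larger balls $M_1$, $M_2$, obtained by adding collars, with
\[
M\subset M_1^{int},\qquad M_1\subset M_2^{int},\qquad M_2\subset K^{int},
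\]
and a finite union $\cP$ of rich families, such that every nonzero covector over $M_2$ is conormal to an interior member of $\cP$. The members of $\cP$ can be taken as close as we wish to those of a given ample collection. If $g_0$ is analytic we use the analytic families of Lemma \ref{ift}.

\section{Ellipticity of the normal operator}\label{s:ell}

\subsection{The prolonged system}
Let
\[
(\cE f)_{ab}=g^{cd}\big(\nabla_a\nabla_bf_{cd}+\nabla_c\nabla_df_{ab}-\nabla_c\nabla_af_{bd}-\nabla_c\nabla_bf_{ad}\big),
\]
which is $-2$ times the linearized Ricci tensor. Our unknown is
\[
Jf=(\rho,X,f):=(\cE f,\nabla f,f).
\]
Where $\delta f=0$, it satisfies a first order system $\cD Jf=0$ made of the following equations:
\begin{itemize}
\item $\nabla f=X$, and the Ricci identity for $\nabla_aX_{bcd}-\nabla_bX_{acd}$;
\item the formula expressing $\rho$ through $\nabla X$;
\item $\nabla(\delta f)=0$, with $\delta f$ written in terms of $X$ and $f$;
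\item the linearized Bianchi identity, by which $\nabla^a\rho_{ab}-\frac12\nabla_b\tr\rho$ is linear in $X$ and $f$.
\end{itemize}
The kernel $\cK_\xi$ of the principal symbol of $\cD$ at $\xi\neq0$ consists of the triples $(\rho,\xi\otimes h,0)$ such that
\begin{gather}
\sigma(\delta)h=0,\qquad \rho(\xi^\sharp,\cdot)=\tfrac12(\tr\rho)\xi,\label{k1}\\
(\tr h)\,\xi\otimes\xi+g(\xi,\xi)h-\xi\otimes h(\xi^\sharp,\cdot)-h(\xi^\sharp,\cdot)\otimes\xi=0.\label{k2}
\end{gather}

Let $P\subset\ker\xi$ be a spacelike plane of codimension two. At least one of its null normals $k$ has $\xi(k)\neq0$, and then $k$ and $\xi^\sharp$ span $P^\perp$. We call $h$ \emph{tangential} if $h(P^\perp,\cdot)=0$.

\begin{lemma}\label{tt}
A solution $h$ of \eqref{k2} is the sum of a potential tensor and a trace-free tangential tensor.
\end{lemma}

\begin{proof}
Potential tensors solve \eqref{k2}. Since $v\mapsto\xi(k)v+v(k)\xi$ is invertible, we may subtract one and assume $h(k,\cdot)=0$. Inserting $k$ in \eqref{k2} gives $h(\xi^\sharp,\cdot)=(\tr h)\xi$. Inserting $k$ again gives $\tr h=0$, and so $h(\xi^\sharp,\cdot)=0$.
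\end{proof}

\subsection{A Raychaudhuri identity}
Let the level sets of a submersion $F\colon O\to\R^2$ be spacelike and extremal, with tangent planes $P$ and second fundamental form $\II$. Let $d\mu=dA\,dF$ and $\varphi=\eta\cdot F$, with $\eta\in\R^2$ constant. Let $k$ be a null normal field with $\gamma:=k\varphi\neq0$, and put $\II_k=g(\II,k)$. We write $\delta_0$ for the Dirac mass.

\begin{lemma}\label{ray}
There is a field $a$ of linear forms such that, for $f$ compactly supported in $O$,
\begin{equation}\label{id}
\p_t^2\int\delta_0(t-\varphi)\tr_Pf\,d\mu=\int\delta_0(t-\varphi)\,\gamma^{-2}a(Jf)\,d\mu.
\end{equation}
On $\cK_\xi$, $\xi=d\varphi$, it is given by
\begin{equation}\label{sym}
a(\rho,\xi\otimes h,0)=\rho(k,k)+2\gamma\langle\II_k,h|_P\rangle.
\end{equation}
The coefficients of $a$ are analytic functions of $\eta$ and of finitely many derivatives of $g$, $F$ and $k$.
\end{lemma}

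\begin{proof}
Let $e_i$ be an orthonormal basis of $P$. Put $\Pi=\sum e_i\otimes e_i$, $\tau=\Pi\cdot f=\tr_Pf$ and $k_i=\nabla_{e_i}k$. We write $O(f)$ for terms without derivatives of $f$. Integration by parts shows that $\p_t$ replaces $\tau$ by $\dv_\mu(\tau k/\gamma)$. So $\p_t^2$ replaces it by $\gamma^{-2}(k^2\tau+c_1k\tau+c_0\tau)$, for some functions $c_0$, $c_1$.

We have $g^{-1}=\Pi+k\otimes l+l\otimes k$, where $l$ is the other null normal. The last two terms contribute $(\nabla^2_{k,l}f-\nabla^2_{l,k}f)(k,k)=O(f)$ to $\cE f(k,k)$. Hence
\[
\cE f(k,k)=\Pi\cdot\nabla^2_{k,k}f+\sum_i\big[\nabla^2_{e_i,e_i}f(k,k)-2\nabla^2_{e_i,k}f(k,e_i)\big]+O(f).
\]
Define the $1$-form $Z(v)=\nabla_vf(k,k)-2\nabla_kf(k,v)$. The leaves are extremal, so the divergence of $Z^\top$ along them is $\sum_i(\nabla_{e_i}Z)(e_i)$. The Leibniz rule gives
\begin{align*}
k^2\tau+\dv_PZ^\top={}&\cE f(k,k)+\Pi\cdot\nabla_{\nabla_kk}f+2\nabla_k\Pi\cdot\nabla_kf+O(f)\\
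&+2\sum_i\big[\nabla_{e_i}f(k_i,k)-\nabla_{k_i}f(k,e_i)-\nabla_kf(k_i,e_i)\big].
\end{align*}
Integrating by parts along the leaves, we replace $-\gamma^{-2}\dv_PZ^\top$ by $-2\gamma^{-3}Z(\nabla^\top\gamma)$. This proves \eqref{id} and defines $a$.

Now substitute an element of $\cK_\xi$ for $Jf$. We have $\xi(e_i)=0$, and $\tr_Ph=0$ by Lemma \ref{tt}. Therefore
\[
a-\rho(k,k)=2\gamma\nabla_k\Pi\cdot h-2\sum_i\big[\xi(k_i)h(k,e_i)+\gamma h(k_i,e_i)\big]+4h(k,\nabla^\top\gamma).
\]
Suppose first that $h$ is tangential. Then $\nabla_k\Pi\cdot h=0$, because the derivative of a projection is off-diagonal. Only $-2\gamma\sum_ih(k_i,e_i)=2\gamma\langle\II_k,h|_P\rangle$ remains.

Suppose next that $h=\xi\otimes v+v\otimes\xi$, and put $w=\Pi v$. Since $\Pi\,d\varphi=0$ identically, the three terms on the right are
\[
-4\gamma\nabla^2\varphi(k,w),\qquad-4\gamma\,\xi(\nabla_wk),\qquad4\gamma\,w(\gamma).
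\]
Their sum is zero because $\gamma=d\varphi(k)$, and $h|_P=0$ as well. By Lemma \ref{tt} these two cases prove \eqref{sym}.
\end{proof}

\begin{lemma}\label{alg}
Let $x_0\in M_2$ and $\xi_0\neq0$. There are finitely many interior members of $\cP$ conormal to $(x_0,\xi_0)$, with null normals $k$ at $x_0$ satisfying $\xi_0(k)\neq0$, such that the forms \eqref{sym} have no common nonzero null vector in $\cK_{\xi_0}$.
\end{lemma}

\begin{proof}
As $\cK_{\xi_0}$ is finite-dimensional, it suffices to show that an element annihilated by all such forms is zero. Take one conormal member, with plane $P$ and normal $k$. By (R1), nearby members with the same plane at $x_0$ realize an open set of trace-free forms $\II_k$. Since $h|_P$ is trace-free, $h|_P=0$. By Lemma \ref{tt}, $h$ is potential, and \eqref{k1} gives $h=0$.

For null $k'$ close to $k$, the plane $\{k',\xi_0^\sharp\}^\perp$ is close to $P$, so it is tangent to a member at $x_0$. Hence $\rho(k',k')=0$ on an open subset of the light cone, which forces $\rho=cg$. The second equation in \eqref{k1} now reads $c=nc/2$, so $c=0$.
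\end{proof}

\subsection{The normal operator as a $\Psi$DO}\label{ss:phase}
Fix one of the probes $\Sigma$ of Lemma \ref{alg}, and translate the parameter so that $\Sigma=\Sigma_0$. By (R1) there are linear coordinates $\sigma=(z,\theta)$, $\theta=(\theta',\theta'')$, with $z\in\R^2$ and $\theta'\in\R^{n-2}$, having two properties. The Jacobi fields of $\p_{z_1},\p_{z_2}$ span the normal space at $x_0$. The Jacobi fields $u_i$ of $\p_{\theta'_i}$ vanish at $x_0$, and the covectors $\xi_0(\nabla u_i)$ form a basis of $T^*_{x_0}\Sigma$.

Near $x_0$ the relation $x\in\Sigma_{z,\theta}$ can be solved as $z=F(x,\theta)$. Choose a basis $\eta_0,\eta_1$ of $\R^2$ with $\eta_0\cdot d_xF(x_0,0)=\xi_0$, and put
\[
\eta=\eta_0+\vartheta\eta_1,\qquad\Theta=(\theta',\vartheta)\in\R^{n-1},\qquad\varphi(x,\Theta)=\eta\cdot F(x,\theta).
\]
We treat $\theta''$ as a parameter. At $(x_0,0)$, the covectors $d_x\varphi=\xi_0$ and $\p_\vartheta d_x\varphi$ span the conormal space, and $\p_{\theta_i'}d_x\varphi$ restricts to $-\xi_0(\nabla u_i)$ on $T\Sigma$. So these $n$ covectors are independent. Write
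\[
\varphi(x,\Theta)-\varphi(y,\Theta)=(x-y)\cdot\Xi,\qquad\Xi=\int_0^1d_x\varphi(y+t(x-y),\Theta)\,dt.
\]
For $x,y$ in a small ball $O$ about $x_0$ and small parameters,
\begin{equation}\label{kur}
(\lambda,\Theta)\mapsto\xi=\lambda\,\Xi(x,y,\Theta),\qquad\lambda>0,
\end{equation}
is a diffeomorphism onto a conic neighborhood of $\xi_0$.

\begin{proposition}\label{micro}
Let $g$ be near $g_0$. If $f$ is smooth and supported in $K$, and $\delta f=0$ in a fixed neighborhood of $M_2$, then
\[
\|f\|_{H^1(M_2)}\leq C\big(\|T_gf\|_{C^{n+3}(\cP)}+\|f\|_{L^2}\big).
\]
\end{proposition}

\begin{proof}
Let first $g=g_0$. Consider the localized normal operator
\[
Qf(x)=\chi_0(x)\int e^{i\lambda\eta\cdot(F(x,\theta)-z)}\lambda^{n+1}\beta(\lambda)\,b_1(z)\,b_2(\theta,\vartheta)\,T_gf(z,\theta)\,dz\,d\theta\,d\vartheta\,d\lambda.
\]
Here $\beta$ is smooth, vanishes for $\lambda\leq1$ and equals $1$ for $\lambda\geq2$. The cut-offs $\chi_0,b_1,b_2\geq0$ have small supports and equal $1$ near $x_0$, $0$, $0$. Integrating by parts $n+3$ times in $z$ gives $\|Qf\|_{L^2}\leq C\|T_gf\|_{C^{n+3}}$.

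The Schwartz kernel of $Q$ at $(x,y)$ is an integral in $(\lambda,\vartheta)$ and over the manifold $\{\sigma:y\in\Sigma_\sigma\}$, whose tangent space is $\ker\Phi_y$. At $x=x_0$, $\sigma=0$, $\vartheta=0$, the $\sigma$-differential of $\eta\cdot(F-z)$ is $-\xi_0\circ\Phi_{x_0}$. By (R2) it does not vanish on $\ker\Phi_y$ when $y\neq x_0$. So, if the supports are small, nonstationary phase shows that the kernel is smooth for $y\in K$ outside a fixed ball about $x_0$ compactly contained in $O$.

On fields supported in $O$, the substitution \eqref{kur} shows that $Q$ is a $\Psi$DO. By pseudolocality, up to a smoothing operator we may replace $f$ by $\chi f$, where $\chi=1$ near $\supp\chi_0$. Shrinking the supports of $\chi_0$ and $b_2$, we arrange that $b_1(F)=1$ on $\supp\chi$. By \eqref{id},
\[
\lambda^2\int e^{-i\lambda\eta\cdot z}\,T_g(\chi f)\,dz=-\int e^{-i\lambda\varphi}\gamma^{-2}a(J(\chi f))\,d\mu.
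\]
The remaining factor $\lambda^{n-1}$ is absorbed by the Jacobian of \eqref{kur}. Hence $Q=SJ$ modulo a smoothing operator, where $S$ is a $\Psi$DO of order zero. Its principal symbol at $(x_0,\xi_0)$ is a nonzero multiple of an average of $a(x_0,\cdot)$ over points of $\supp b_2$, with positive weights. This average tends to the form $a$ of $\Sigma$ as $\supp b_2$ shrinks.

Construct such an operator $S_j$ for each probe of Lemma \ref{alg}. The principal symbols of the $S_j$ and of $\cD$ are then jointly injective near $(x_0,\xi_0)$. Finitely many such neighborhoods cover the unit covectors over $M_2$, and the elliptic estimate gives
\[
\|Jf\|_{L^2(M_2)}\leq C\big(\|T_gf\|_{C^{n+3}(\cP)}+\|Jf\|_{H^{-2}}+\|f\|_{L^2}\big).
\]
Since $\|Jf\|_{H^{-2}}\leq C\|f\|_{L^2}$, this is the claim for $g_0$.

For $g$ near $g_0$ we use the same coordinates and cut-offs. The constants depend on the lower bounds for the symbols and phases, and on a number of derivatives of the families that is determined by $n$. By Lemma \ref{ift} they are uniform.
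\end{proof}

\section{Stability estimates}\label{s:stab}

Let $\cX_g$ be the space of all $f\in H^1(N)$ such that $\delta f=0$ in $N$ and $f=d_gV$ in $N\setminus M_1$, for some $V\in H^1(N\setminus M_1)$ vanishing on $\p N$. It contains $f^s$ whenever $f$ is supported in $M$. Fix a cut-off $\kappa$ that is $0$ near $M_2$ and $1$ near $N\setminus K^{int}$. For $f\in\cX_g$ put
\[
\tilde f=f-d_g(\kappa V).
\]
This field is supported in $K^{int}$ and equals $f$ near $M_2$.

\begin{proposition}\label{fred}
For $g$ near $g_0$ and smooth $f\in\cX_g$,
\begin{equation}\label{lin}
\|f\|_{H^1(N)}\leq C\big(\|T_gf\|_{C^{n+3}(\cP)}+\|f\|_{L^2}\big).
\end{equation}
\end{proposition}

\begin{proof}
We have $\delta d_gV=0$ outside $M_1$. Elliptic regularity up to $\p N$ and Lemma \ref{korn} show that $V$ is smooth there and
\[
\|V\|_{H^2(N\setminus M_2)}\leq C\|V\|_{H^1(N\setminus M_1)}\leq C\|f\|_{L^2}.
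\]
This bounds $\|f\|_{H^1(N\setminus M_2)}$ and $\|\tilde f\|_{L^2}$. By \eqref{kernel}, $T_g\tilde f=T_gf$. Now apply Proposition \ref{micro} to $\tilde f$.
\end{proof}

\begin{proposition}\label{nonlin}
For $g_1,g_2$ near $g_0$, the field $f=\hat g_2-\hat g_1$ satisfies
\[
\|f\|_{H^1}\leq C\big(\|A_{g_2}-A_{g_1}\|_{C^{n+3}(\cP)}+\|g_2-g_1\|_{C^m(N\setminus M)}+\|f\|_{L^2}\big).
\]
If \eqref{lin} holds without its last term, then so does this estimate.
\end{proposition}

\begin{proof}
Take $s$ so large that \eqref{taylor} holds and $H^s\subset C^{n+3}$. Use Lemma \ref{gauge} with an index at least $2s$, and so large that the preceding results apply to $\hat g_1$ and $\hat g_2$. Note that $A_{\hat g_i}=A_{g_i}$.

Extend $(g_1-g_2)|_{N\setminus M}$ to a smooth field on $N$ of comparable $C^m$ norm, and add it to $g_2$. Since $\hat g$ and $A_g$ are Lipschitz in $g$, this reduces the proof to the case where $g_1=g_2$ outside $M$.

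Write $g=\hat g_1$ and $\psi_{g_1}^{-1}\circ\psi_{g_2}=\mathrm{id}+W$. Let $\Omega$ be the complement of a ball lying strictly between $M$ and $M_1$. On $\Omega$,
\[
f=(\mathrm{id}+W)^*g-g=d_gW+q,\qquad\|q\|_{H^s(\Omega)}\leq C\|W\|^2_{H^{s+1}(\Omega)}.
\]
As $W$ is small, Lemma \ref{korn} gives $\|W\|_{H^{s+1}(\Omega)}\leq C\|f\|_{H^s}$. Hence $\|q\|_{H^s(\Omega)}\leq C\|f\|_{H^s}^2$.

Let $\chi$ be supported in $\Omega$ and equal to $1$ outside $M_1$. Since $\delta f=0$, the field $(f-\chi q)^s=f-(\chi q)^s$ belongs to $\cX_g$, and its transform is $T_gf-T_g(\chi q)$. From \eqref{lin} and \eqref{taylor} we obtain
\[
\|f\|_{H^1}\leq C\big(\|A_{g_2}-A_{g_1}\|_{C^{n+3}(\cP)}+\|f\|_{L^2}+\|f\|_{L^2}\|f\|_{H^{2s}}\big).
\]
The last term is absorbed because $\|f\|_{H^{2s}}$ is small. The middle term comes only from \eqref{lin}.
\end{proof}

\section{S-injectivity for analytic metrics}\label{s:an}

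In this section $g_0$ is analytic and $T=T_{g_0}$.

\subsection{Analytic regularity}
We use two standard facts.
\begin{enumerate}
\item[(A1)] The analytic wave front set obeys the same rules as the smooth one under analytic pull-backs, products, integration along fibers and the action of kernels \cite[Section 8.5]{H}.
\item[(A2)] Let $p(x,y,\xi)$ be analytic and homogeneous of degree zero in a conic neighborhood of $(x_0,x_0,\xi_0)$. Let $c$ be a smooth cut-off on the sphere, with small support, equal to $1$ near $\xi_0/|\xi_0|$. Then the kernel $\int e^{i(x-y)\cdot\xi}c(\xi/|\xi|)p\,d\xi$ acts microlocally near $(x_0,\xi_0)$ as an analytic $\Psi$DO with principal symbol $(2\pi)^np(x,x,\xi)$. A system of such operators and of analytic differential operators, whose principal symbols are jointly injective at $(x_0,\xi_0)$, is microlocally analytic hypoelliptic there. See \cite[Chapters II, III]{SKK} and \cite[Chapter V]{Tr}.
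\end{enumerate}

\begin{proposition}\label{anreg}
Let $f\in L^2$ be supported in $K^{int}$, with $\delta f=0$ near $M_2$ and $Tf=0$ as a distribution on $\cP^{int}$. Then $f$ is analytic in $M_2^{int}$.
\end{proposition}

\begin{proof}
Fix $(x_0,\xi_0)$ and a probe $\Sigma$ from Lemma \ref{alg}. We use the notation of Section \ref{ss:phase}, with $\theta''=0$ in $\varphi$. Let $\chi$ be supported in $O$ and equal to $1$ near $x_0$, and put $U=J(\chi f)$. By \eqref{id},
\[
v(t,\Theta):=\int\delta_0(t-\varphi)\gamma^{-2}a(U)\,d\mu=\p_t^2\int\delta_0(t-\eta\cdot z)\,T(\chi f)(z,\theta',0)\,dz.
\]
We claim that
\begin{equation}\label{wfv}
\big(0,0;\,dt-\p_\Theta\varphi(x_0,0)\,d\Theta\big)\notin\WF(v).
\end{equation}
The kernel of $T$ is an analytic density on the incidence manifold. By (A1), for any $f_1$ supported in $K^{int}$, the covectors of $\WF(Tf_1)$ at $\sigma$ have the form $\xi\circ\Phi_y$, with $y\in\Sigma_\sigma\cap\supp f_1$ and $\xi\neq0$ conormal. For $y\in O$ these are the covectors $\eta'\cdot(dz-\p_\theta F(y,\theta)\,d\theta)$ with $\eta'\neq0$. In particular $T(\chi f)$ can be restricted to $\theta''=0$.

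Suppose \eqref{wfv} fails. Its covector then comes from a covector of $\WF(T(\chi f))$ with $\eta'=\eta_0$, at a point where $\theta=0$ and $\eta_0\cdot z=t=0$. Comparing $d\vartheta$-components gives $\eta_1\cdot z=0$, so $z=0$ and $y\in\Sigma$. Comparing $d\theta'$-components gives $\p_{\theta'}\varphi(y,0)=\p_{\theta'}\varphi(x_0,0)$, so $y=x_0$ if $O$ is small. But $T(\chi f)=-T((1-\chi)f)$. Hence $\xi_0\circ\Phi_{x_0}=\xi\circ\Phi_{y'}$ for some $y'\neq x_0$, which contradicts (R2).

Let $G(t)=\int_0^\infty e^{i\lambda t}\lambda^{n-1}d\lambda$, a multiple of $(t+i0)^{-n}$. Let $b(\Theta)$ be a cut-off with small support, equal to $1$ near $0$. Put
\[
S_bU(x)=\int b(\Theta)\,(G*_tv)(\varphi(x,\Theta),\Theta)\,d\Theta.
\]
All covectors of $\WF(v)$ have nonzero $dt$-component. By (A1), a covector of $\WF(S_bU)$ at $x_0$ is therefore $\lambda\,d_x\varphi(x_0,\Theta)$ with $\lambda>0$, where either $b$ is not analytic at $\Theta$, or $dt-\p_\Theta\varphi(x_0,\Theta)\,d\Theta$ lies in $\WF(v)$ at $(\varphi(x_0,\Theta),\Theta)$. The direction $\xi_0$ occurs only for $\Theta=0$. So \eqref{wfv} gives $(x_0,\xi_0)\notin\WF(S_bU)$.

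The kernel of $S_b$ is $\int G(\varphi(x,\Theta)-\varphi(y,\Theta))\,a_1(y,\Theta)\,b(\Theta)\,d\Theta$, where $a_1$ is a positive analytic multiple of $a$. Replace $b(\Theta)$ by $c(\Xi/|\Xi|)$. By \eqref{kur} this gives an operator $S$ as in (A2), whose principal symbol at $(x_0,\xi_0)$ is a nonzero multiple of $a$.

We check that the replacement is harmless. For $O$ small, the function $b-c(\Xi/|\Xi|)$ vanishes when $|\Theta|\leq\epsilon$, with $\epsilon>0$ independent of $O$. In each covector of its analytic wave front set, the $(x,y)$-component is bounded by a constant times the $\Theta$-component. The covectors of the factor $G$ have $x$-component $\lambda\,d_x\varphi(x,\Theta)$ and $\Theta$-component of size at most $C\lambda|x-y|$. Integration in $\Theta$ retains only those sums whose $\Theta$-component is zero. Their $x$-components lie within $C\lambda\operatorname{diam}O$ of $\lambda\,d_x\varphi(x_0,\Theta)$, with $|\Theta|\geq\epsilon$. If $\operatorname{diam}O\ll\epsilon$, they are not parallel to $\xi_0$. Thus $(x_0,\xi_0)\notin\WF(SU)$.

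We do this for each probe of Lemma \ref{alg}, with the same $\chi$. Since $\cD U=0$ near $x_0$, (A2) gives $(x_0,\xi_0)\notin\WF(U)$. The covector was arbitrary, so $f$ is analytic.
\end{proof}

\subsection{S-injectivity and its stability under perturbation}

\begin{proposition}\label{inj}
If $f\in\cX_{g_0}$ and $T\tilde f=0$ on $\cP^{int}$, then $f=0$.
\end{proposition}

\begin{proof}
By Proposition \ref{anreg}, $f$ is analytic in $M_2^{int}$. In the connected shell $M_2^{int}\setminus M_1$ we have $f=d_{g_0}V$. Any local solution of this equation satisfies, with $v=V^\flat$,
\[
\nabla_a\nabla_bv_c=\tfrac12(\nabla_af_{bc}+\nabla_bf_{ac}-\nabla_cf_{ab})+(\text{curvature})\cdot v.
\]
So along line segments $(v,\nabla v)$ solves a linear ODE with analytic coefficients and source. Given a solution near the center of a Euclidean ball in $M_2^{int}$, integrate this ODE along the radii. The result is analytic in the ball and equals the given solution near the center. Hence it solves $d_{g_0}V=f$ in the whole ball.

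Thus $V$ continues analytically along every path in the simply connected set $M_2^{int}$, and so it extends to $N$ with $f=d_{g_0}V$. Now $\delta d_{g_0}V=0$ and $V|_{\p N}=0$, and Lemma \ref{korn} gives $V=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
We show that, in a $C^m$-neighborhood of an ample analytic $g_0$, estimate \eqref{lin} holds without its last term. Otherwise there are $g_j\to g_0$ in $C^m$ and smooth $f_j\in\cX_{g_j}$ with $\|f_j\|_{H^1}=1$ and $T_{g_j}f_j\to0$ in $C^{n+3}(\cP)$. Along a subsequence $f_j\to f$ weakly in $H^1$ and strongly in $L^2$. By \eqref{lin}, $f\neq0$. By Lemma \ref{korn} we may assume that the fields $V_j$ converge weakly in $H^1(N\setminus M_1)$. Then $f\in\cX_{g_0}$ and $\tilde f_j\to\tilde f$ weakly in $L^2$.

The incidence manifold submerses onto its image over $K^{int}$. So the transposes of $T_{g_j}$, applied to a test function on $\cP^{int}$, converge locally uniformly in $K^{int}$. Hence $T\tilde f=0$, which contradicts Proposition \ref{inj}.

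Part (a) follows by applying the improved estimate to $f^s$ from \eqref{dec}. Part (b) follows from Proposition \ref{nonlin}, with $\psi=\psi_{g_2}\circ\psi_{g_1}^{-1}$. Let $\mathcal G$ be the union of these neighborhoods over all ample analytic $g_0$. It is dense because ampleness is open and polynomial metrics are dense.
\end{proof}

\section{Generic uniqueness}\label{s:gen}

We first reduce Theorem \ref{global} to countably many cases. The spaces of metrics, boundaries and probes are second countable. By Lemma \ref{ift}, all probes of all metrics lie on countably many \emph{branches}, that is, continuous maps $(g,\Gamma)\mapsto\Sigma(g,\Gamma)$ defined on products of open sets.

Choose finitely many pairs of branches $\Sigma_j,\Sigma_j'$, and sets $\cV_j$ of boundaries from a countable basis, on which these branches are defined. Let $\cZ$ be the set of pairs $(g,g')$ in their domains such that:
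\begin{itemize}
\item $g=g'$ outside $M$;
\item $\Sigma_j(g,\Gamma)$ and $\Sigma'_j(g',\Gamma)$ have equal areas for all $j$ and all $\Gamma\in\cV_j$;
\item these probes $\Sigma_j'(g',\Gamma)$ form an ample collection.
\end{itemize}
There are countably many sets $\cZ$. By Section \ref{s:fam} and compactness, each pair satisfying the hypotheses of Theorem \ref{global} lies in one of them. We fix $\cZ$ and mark the objects of the second metric with a prime.

Call $(g,g')\in\cZ$ \emph{aligned} if, for every $j$, every $\Gamma\in\cV_j$ and every nonzero conormal $\xi$ at an interior point $x$ of $\Sigma_j(g,\Gamma)$, there is a conormal $\xi'$ at some $y\in\Sigma_j'(g',\Gamma)$ with
\begin{equation}\label{al}
\xi\circ\Phi_x=\xi'\circ\Phi'_y
\end{equation}
on all variations of $\Gamma$.

\subsection{Pairs that are not aligned}

\begin{lemma}\label{meager}
If $(g_0,g_0')\in\cZ$ is not aligned, it has a neighborhood in $\cZ$ whose projection to the first factor is nowhere dense.
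\end{lemma}

\begin{proof}
Apply Proposition \ref{nonlin} with reference metric $g_0'$ and a family $\cP$ taken from the primed branches over the $\cV_j$. By compactness of $H^1\subset L^2$, its last term can be replaced by $|\Lambda f|$ for a bounded linear map $\Lambda\colon L^2\to\R^p$, $p\geq1$. On $\cZ$ the primed areas equal the unprimed ones, which are Lipschitz in $g$. So any two pairs $(g_1,g_1')$, $(g_2,g_2')$ in $\cZ$ close to $(g_0,g_0')$ satisfy
\begin{equation}\label{partner}
\|f\|_{H^1}\leq C_0\big(\|g_2-g_1\|_{C^m}+|\Lambda f|\big),\qquad f=\hat g_2'-\hat g_1'.
\end{equation}

\emph{Test functionals.} Let \eqref{al} fail for $\Gamma,x,\xi$, and let $\Sigma,\Sigma'$ be the two probes. Then $(\xi\circ\Phi_x,\Phi_y')$ is onto for every $y\in\Sigma'$, boundary points included. By compactness this remains true within some finite-dimensional family $\Gamma_\sigma\subset\cV_j$ centered at $\Gamma$. We enlarge the family so that $\Phi_x$ is also onto. In the rest of the proof, $A$ and $T$ refer to this family.

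Near $x$, write the probes of $g_0$ as $z=F(\cdot,\theta)$ with $\sigma=(z,\theta)$, and let $\eta\cdot d_xF(x,0)=\xi$. For a cut-off $b\geq0$ with small support and $b(0)>0$, set
\[
\ell_\lambda(u)=\int\cos\big(\lambda\eta\cdot(F(x,\theta)-z)\big)\,b(\sigma)u(\sigma)\,d\sigma.
\]
The functional $\ell_\lambda T'_{g_0'}$ is given by a density on $N$, whose value at $y$ is an integral over $\{\sigma:y\in\Sigma'_\sigma\}$. These manifolds have no boundary in $\supp b$, and they depend smoothly on $y$ up to $\p N$. The phase has differential $-\xi\circ\Phi_x$ at $\sigma=0$, so it is uniformly nonstationary on them. Hence
\begin{equation}\label{small}
\|\ell_\lambda T'_{g_0'}\|_{L^2(N)\to\R}=O(\lambda^{-\infty}).
\end{equation}

On the other hand, let $H$ be a smooth compactly supported tensor field on $\R^n$. As $\lambda\to\infty$,
\[
\ell_{i\lambda}T_{g_0}\big[\lambda^nH(\lambda(\cdot-x))\big]\to\iint\cos\big(i\,y\cdot\xi(\theta)\big)\tr_{P(\theta)}H(y)\,b_0(\theta)\,d\theta\,dy
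\]
for each integer $i=1,\dots,p+1$. Here $\xi(\theta)=\eta\cdot d_xF(x,\theta)$, $P(\theta)=\ker d_xF(x,\theta)$, and $b_0\geq0$ is not identically zero. These $p+1$ limit functionals are linearly independent. Indeed, on multiples of $g_0(x)$ they are Fourier transforms of nonzero positive measures, whose supports reach the distinct radii $i\max|\xi(\theta)|$.

Put $\ell=(\ell_\lambda,\ell_{2\lambda},\dots,\ell_{(p+1)\lambda})$. For large $\lambda$ we thus obtain smooth fields $h_t$, linear in $t\in\R^{p+1}$, with
\[
\tfrac12\ell T_{g_0}h_t=t,\qquad\|h_t\|_{C^m}\leq B|t|,\qquad B=C\lambda^{n+m}.
\]
By \eqref{small} we can fix $\lambda$ so that $\|\ell T'_{g_0'}\|\leq(8C_0B)^{-1}$. The density of $\ell T'$ depends continuously on the metric. So Lemma \ref{ift} and \eqref{taylor} give a neighborhood $\mathcal W\subset\cZ$ of $(g_0,g_0')$ in which any two pairs satisfy
\begin{gather*}
|\ell(A_{g_2}-A_{g_1})-\tfrac12\ell T_{g_0}(g_2-g_1)|\leq(4B)^{-1}\|g_2-g_1\|_{C^m},\\
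|\ell(A'_{g_2'}-A'_{g_1'})|\leq(4C_0B)^{-1}\|f\|_{H^1}.
\end{gather*}
The primed and unprimed areas are equal. With \eqref{partner} this yields
\begin{equation}\label{count}
|\tfrac12\ell T_{g_0}(g_2-g_1)|\leq(2B)^{-1}\|g_2-g_1\|_{C^m}+(4B)^{-1}|\Lambda\hat g_2'-\Lambda\hat g_1'|.
\end{equation}

\emph{Counting.} Suppose the projection of $\mathcal W$ is dense in a nonempty open set. This set contains $\{g_*+h_t:|t|\leq r_0\}$ for some $g_*$ and $r_0>0$. For each $t\in\epsilon\mathbf Z^{p+1}$ with $|t|\leq r_0$, choose $(g_t,g_t')\in\mathcal W$ with $\|g_t-g_*-h_t\|_{C^m}\leq\epsilon^2$.

There are at least $c\epsilon^{-p-1}$ such $t$, while the points $\Lambda\hat g_t'$ lie in a fixed bounded subset of $\R^p$. So for some $t\neq t'$ they differ by $O(\epsilon^{1+1/p})$. Then \eqref{count} gives $|t-t'|\leq\frac12|t-t'|+o(\epsilon)$. For small $\epsilon$ this contradicts $|t-t'|\geq\epsilon$.
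\end{proof}

\subsection{Aligned pairs}
Identifying points through $\Phi_x$ is in the spirit of the Poisson embedding of \cite{LLS}. Step 2 below is the argument behind B\"acklund's classical theorem that contact transformations in codimension at least two are point transformations.

\begin{lemma}\label{locisom}
If $(g,g')\in\cZ$ is aligned, every point of $(N^{int},g')$ has a neighborhood isometric to an open subset of $(N^{int},g)$.
\end{lemma}

\begin{proof}
Outside $M$ the identity serves, and $M$ is covered by the primed probes. So fix $\Gamma\in\cV_j$ and its two probes $\Sigma,\Sigma'$.

\emph{Step 1: a map $\Sigma\to\Sigma'$.} The point $y$ in \eqref{al} is interior, since a nonzero smooth density is not a point mass. By Lemma \ref{runge}, nonzero functionals $\xi'\circ\Phi'_y$ at distinct interior points are linearly independent. Applying \eqref{al} to two independent conormals and to their sum shows that $y$ does not depend on $\xi$. Thus there is a unique $y=y(x)$ with $\ker\Phi'_y=\ker\Phi_x$.

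Let $\mathbf n,\mathbf n'$ be the outward unit conormal vectors of $\Gamma$ in $\Sigma,\Sigma'$. Equality of the first variations of area gives $\mathbf n'-\mathbf n=c\nabla r$. Then
\[
0=g(\mathbf n'-\mathbf n,\mathbf n'+\mathbf n)=c\,dr(\mathbf n'+\mathbf n),
\]
so $c=0$. As local graphs, the two probes solve the same quasilinear system with scalar elliptic principal part, with the same Cauchy data. By \cite{Ar} they agree on a collar of $\Gamma$. The same holds for all nearby boundaries, on a fixed collar. Therefore $y(x)=x$ near $\p\Sigma$.

\emph{Step 2: a point transformation.} Fix an interior point $x_0\in\Sigma$, and let $y_0=y(x_0)$. Take a finite-dimensional family $\Gamma_\sigma$ for which (R1) holds at $x_0$ and at $y_0$. Then $x\mapsto\ker\Phi_x$ and $y\mapsto\ker\Phi'_y$ are immersions into a Grassmannian near these points. By compactness we can enlarge the family so that every $\Phi_y'$, $y\in\Sigma'$, is onto, and its kernel differs from that of $\Phi'_{y_0}$ unless $y=y_0$. It follows that the point $y(x,\sigma)$ of Step 1 is continuous at $(x_0,0)$. It is then smooth near $(x_0,0)$, and an immersion in $x$.

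In local coordinates write the probes as graphs of $\R^2$-valued functions $w(x,\sigma)$ and $w'(y,\sigma)$. For fixed $x$ consider the following $1$-forms in $\sigma$, where $b=1,2$ and $y=y(x,\sigma)$ is substituted after differentiation:
\[
\alpha^b=d_\sigma w^b,\qquad\alpha'^b=(d_\sigma w'^b)(y,\sigma),\qquad\beta^b_i=(\p_{y^i}d_\sigma w'^b)(y,\sigma).
\]
The forms $\alpha$ are closed and have the same span as the forms $\alpha'$. Hence
\[
d\alpha'^b=\sum_id_\sigma y^i\wedge\beta_i^b\equiv0\pmod\alpha.
\]
By (R1), the forms $\alpha'^b,\beta^b_i$ are linearly independent. Cartan's lemma shows that, modulo $\alpha$, each $d_\sigma y^i$ lies both in the span of the $\beta^1_j$ and in the span of the $\beta_j^2$. So $d_\sigma y\equiv0$ modulo $\alpha$, and the same holds for the differential of $w'(y(x,\sigma),\sigma)$.

Thus the point $(y,w'(y,\sigma))$ is locally constant on the fibers of the submersion $(x,\sigma)\mapsto(x,w(x,\sigma))$. It defines a smooth map $\psi$, on a neighborhood of $x_0$ in $N$, that takes each $\Sigma_\sigma$ into $\Sigma'_\sigma$. Its differential is invertible on $T\Sigma$, and also on the normal space, where it takes $\Phi_x$ to $\Phi_y'$. So $\psi$ is a local diffeomorphism.

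\emph{Step 3: $\psi$ is an isometry.} The $\Sigma_\sigma$ are extremal for both $g$ and $\tilde g=\psi^*g'$. By (R1), at each point near $x_0$ they realize an open set of planes $P$ and of $g$-trace-free forms $\II$. The second fundamental form for $\tilde g$ is $\II+(\tilde\nabla-\nabla)$ modulo $P$. So the $\tilde g|_P$-trace annihilates all $g|_P$-trace-free forms, and $\tilde g|_P$ is proportional to $g|_P$.

Take independent $v_1,v_2\in P$. Each $v$ close to $v_1$ lies with $v_2$ in a plane close to $P$. Hence $\tilde g(v,v)/g(v,v)$ is constant near $v_1$, and $\tilde g=cg$ for a function $c>0$. By the conformal transformation law of mean curvature, $\nabla c$ lies in all these planes. So $c$ is locally constant.

Along $\Sigma$ the factor $c$ is determined by the map $y$. As $\Sigma$ is connected and $y(x)=x$ near its boundary, $c=1$. Finally, $y\colon\Sigma\to\Sigma'$ is a local diffeomorphism with open and closed image, so it is onto.
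\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
As in \cite{Su}, we use that a generic metric has no nontrivial local isometries. Let $R_g$ be the scalar curvature, and put
\[
I_g=(R_g,\Box_gR_g,\dots,\Box_g^{2n}R_g)\colon N^{int}\to\R^{2n+1}.
\]
As a function of the jet of $g$ at $x$, this is a submersion. Indeed, take a conformal variation $2ug$ with $u$ vanishing to order $2j+2$ at $x$. It leaves $\Box^iR(x)$ unchanged for $i<j$, and it changes $\Box^jR(x)$ by $-2(n-1)\Box^{j+1}u(x)$, which can be prescribed. So the condition $I_g(x)=I_g(y)$ has codimension $2n+1>2n$ in the space of pairs of jets at distinct points. By the multijet transversality theorem \cite[Section II.4]{GG}, $I_g$ is injective for a residual set of metrics.

By Lemma \ref{meager} and second countability, the first components of the non-aligned pairs in all the sets $\cZ$ form a meager set. Let $\mathcal R$ consist of the metrics outside this set for which $I_g$ is injective.

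Let $g\in\mathcal R$ and $g'$ satisfy the hypotheses of the theorem. The pair is aligned, so Lemma \ref{locisom} provides local isometries from $(N^{int},g')$ to $(N^{int},g)$ near every point. Each of them equals $I_g^{-1}\circ I_{g'}$. Hence they fit together to a local isometry $\psi\colon N\to N$, which is the identity outside $M$ and preserves the interior. It is a covering map, and boundary points have one preimage. So it is a diffeomorphism.
\end{proof}

\section{Adaptation of the proofs for minimal hypersurfaces}\label{s:riem}

\begin{proof}[Proof of Theorem \ref{riem}]
Let $g$ be Riemannian, $n\geq3$, and let the probes be hypersurfaces. In Section \ref{ss:phase} we now have $z\in\R$, $\Theta=\theta'\in\R^{n-1}$ and $\varphi=F$, and the variable $\vartheta$ is absent. Apart from this, the signature and the codimension entered the proof of Theorem \ref{stab} only through the system $\cD$ and Lemmas \ref{tt}--\ref{alg}. We give their replacements.

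Put $\omega=d\tr f-\dv f$ and $Jf=(\rho,X,f)=(\dv\omega,\nabla f,f)$, so that $\rho$ is now a scalar. Define $\cD$ as before, without the Bianchi identity. With $P=\ker\xi$, the space $\cK_\xi$ consists of the triples $(\rho,\xi\otimes h,0)$ such that $\sigma(\delta)h=0$ and $\tr_Ph=0$.

Let the level sets of $\varphi$ be minimal, and put $\gamma=|d\varphi|$ and $k=\nabla\varphi/\gamma$. Then $\dv k=0$ and $\nabla_kk=\gamma^{-1}\nabla^\top\gamma$. The integral of $\tr_Pf$ over $\{\varphi=t\}$ is the flux of $(\tr f)k-f(k,\cdot)^\sharp$. By the divergence theorem, its $t$-derivative is the flux of $\gamma^{-1}(\omega^\sharp-\langle f,\nabla k\rangle k)$. A second differentiation gives \eqref{id} with
\[
a(Jf)=\dv\omega-\gamma^{-1}\omega(\nabla\gamma)-\langle\nabla_kf,\nabla k\rangle+O(f).
\]
On $\cK_\xi$ we have $\omega(k)=0$ and $\omega|_P=-\gamma h(k,\cdot)|_P$. So the second term equals $h(k,\nabla^\top\gamma)$, and the third equals $\gamma\langle\II_k,h|_P\rangle-h(k,\nabla^\top\gamma)$. Thus \eqref{sym} becomes
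\[
a(\rho,\xi\otimes h,0)=\rho+\gamma\langle\II_k,h|_P\rangle.
\]
If this vanishes for an open set of trace-free forms $\II_k$, then $h|_P=0$ and $\rho=0$. Since $P=\ker\xi$, the tensor $h$ is potential, and $\sigma(\delta)h=0$ gives $h=0$. This replaces Lemma \ref{alg}, and the rest of the proof is unchanged.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABN} S. Alexakis, T. Balehowsky and A. Nachman, Determining a Riemannian metric from minimal areas, \emph{Adv. Math.} 366 (2020), 107025.
\bibitem{ALLS} S. Alvarez, T. Lefeuvre, B. Lowe and G. A. Smith, Foliated Plateau problems, surface Radon transforms, and boundary area rigidity in dimension three, arXiv:2609.29470.
\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957), 235--249.
\bibitem{BCFK} N. Bao, C. Cao, S. Fischetti and C. Keeler, Towards bulk metric reconstruction from extremal area variations, \emph{Classical Quantum Gravity} 36 (2019), 185002.
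\bibitem{BLST} L. Busch, T. Liimatainen, M. Salo and L. Tzou, Generalized boundary rigidity and minimal surface transform, arXiv:2510.23366.
\bibitem{BMO} L. Busch, S. Mu\~noz-Thon and L. Oksanen, (In)stability results for the light ray transform, arXiv:2609.14387.
\bibitem{CLLT} C. C\^arstea, M. Lassas, T. Liimatainen and L. Tzou, Recovering a Riemannian manifold from minimal surface areas, arXiv:2610.13405.
\bibitem{Ch} C.-K. K. Chien, On evolution of mean curvature and minimal areas in general codimension for inverse problems, arXiv:2611.11837.
\bibitem{CDS} C. Croke, N. Dairbekov and V. Sharafutdinov, Local boundary rigidity of a compact Riemannian manifold with curvature bounded above, \emph{Trans. Amer. Math. Soc.} 352 (2000), 3937--3956.
\bibitem{dHSUZ} M. V. de Hoop, T. Saksala, G. Uhlmann and J. Zhai, Generic uniqueness and stability for the mixed ray transform, arXiv:1909.11172.
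\bibitem{FGHMV} T. Faulkner, M. Guica, T. Hartman, R. Myers and M. Van Raamsdonk, Gravitation from entanglement in holographic CFTs, \emph{J. High Energy Phys.} 03 (2014), 051.
\bibitem{GG} M. Golubitsky and V. Guillemin, \emph{Stable Mappings and Their Singularities}, Springer, 1973.
\bibitem{GSUZ} H. Grebnev, P. Stefanov, G. Uhlmann and H. Zhou, The linearized minimal surfaces problem, arXiv:2606.24682.
\bibitem{Gu} V. Guillemin, On some results of Gel'fand in integral geometry, \emph{Proc. Sympos. Pure Math.} 43 (1985), 149--155.
\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{HRT} V. Hubeny, M. Rangamani and T. Takayanagi, A covariant holographic entanglement entropy proposal, \emph{J. High Energy Phys.} 07 (2007), 062.
\bibitem{LLS} M. Lassas, T. Liimatainen and M. Salo, The Poisson embedding approach to the Calder\'on problem, \emph{Math. Ann.} 377 (2020), 19--67.
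\bibitem{Ma} N. Mandache, Exponential instability in an inverse problem for the Schr\"odinger equation, \emph{Inverse Problems} 17 (2001), 1435--1444.
\bibitem{Mo} C. B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, \emph{Amer. J. Math.} 80 (1958), 198--218.
\bibitem{OAI} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, github.com/openai/math, 2026.
\bibitem{RT} S. Ryu and T. Takayanagi, Holographic derivation of entanglement entropy from AdS/CFT, \emph{Phys. Rev. Lett.} 96 (2006), 181602.
\bibitem{SKK} M. Sato, T. Kawai and M. Kashiwara, Microfunctions and pseudo-differential equations, \emph{Lecture Notes in Math.} 287, Springer, 1973, 265--529.
\bibitem{SU} P. Stefanov and G. Uhlmann, Boundary rigidity and stability for generic simple metrics, \emph{J. Amer. Math. Soc.} 18 (2005), 975--1003.
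\bibitem{Su} T. Sunada, Riemannian coverings and isospectral manifolds, \emph{Ann. of Math.} 121 (1985), 169--186.
\bibitem{Tr} F. Treves, \emph{Introduction to Pseudodifferential and Fourier Integral Operators, Vol. 1}, Plenum, 1980.
\end{thebibliography}

\end{document}
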